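\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\ZM}{\mathbb Z}\newcommand{\RM}{\mathbb R}\newcommand{\CM}{\mathbb C}
\newcommand{\HM}{\mathbb H}\newcommand{\KM}{\mathbb K}\newcommand{\NM}{\mathbb N}
\newcommand{\Aa}{\mathcal A}\newcommand{\Hh}{\mathcal H}\newcommand{\Ff}{\mathcal F}
\newcommand{\Oo}{\mathcal O}\newcommand{\Uu}{\mathcal U}
\newcommand{\OO}{\mathbf O}\newcommand{\one}{\mathbf 1}
\newcommand{\SF}{\operatorname{Sf}}\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Ker}{\operatorname{Ker}}\newcommand{\diam}{\operatorname{diam}}
\begin{document}

\title[Interacting topological insulators in three dimensions]
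{A $\ZM_2$-index for interacting topological insulators and superconductors
in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A $\ZM_2$-valued index is constructed for short-range entangled states of
interacting lattice fermions in dimension three, in each of the five symmetry
classes that have a strong topological phase there. Translation invariance is
not assumed. The index is additive, constant on symmetric phases and determined
by the state in a half-space. For free superconductors it is a sum of
$\ZM_2$-valued spectral flows, and this shows that it is non-trivial in all five
classes. Hence the strong topological insulator and the topological
superconductor cannot be deformed into a product state by symmetric interactions
of any strength, and they have no symmetric short-range entangled boundary.
\end{abstract}

\maketitle

\section{Introduction}

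This paper proves that the three-dimensional topological insulator and its
superconducting relatives remain topological when arbitrary short-range
interactions are allowed. The proof constructs a $\ZM_2$-valued index of
many-body states with the following properties:

(i) symmetric invariance, \hfill (ii) additivity, \hfill (iii) locality, \hfill
(iv) non-triviality.

The idea comes from the $\ZM_2$-valued spectral flow of Carey, Phillips and
Schulz-Baldes \cite{CPS}, recalled in Section~\ref{sec-flow}. That flow records
changes of orientation which the spectrum does not see. For free fermions the
orientation is the fermion parity, and parity still makes sense when there is no
one-particle Hamiltonian. After the preliminaries of Section~\ref{sec-prelim}, we
use two symmetry transformations acting on half-spaces to compress a state
concentrated at a plane into a single vector of Fock space. The parity of this
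vector, or a Chern number if the symmetry is continuous, is an additive
invariant (Section~\ref{sec-plane}). In Section~\ref{sec-def} it is applied to
the surface state left behind when a bulk state is built from a product state
along one path and taken apart along the time reversed path. This defines the
index, and Theorem~\ref{theo-main} gives (i) to (iii). For free superconductors,
Section~\ref{sec-formula} expresses the index by four spectral flows.
Section~\ref{sec-ex} deduces (iv) in all five classes and draws the consequences
(Corollary~\ref{cor-main}).

Let us compare this with what is known. Free fermions in dimension three have a
strong invariant in five symmetry classes \cite{FKM,SRFL,Ki2}. In the notation of
Section~\ref{sec-prelim} these are
\begin{equation}
\label{eq-table}
\begin{tabular}{|c||c|c|c|c|c|}
\hline
class & DIII & AIII & AII & CI & CII\\ \hline
$\KM$ & $\RM$ & $\CM$ & $\CM$ & $\HM$ & $\HM$\\
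$TgT^{-1}$ & $g$ & $g$ & $\overline g$ & $g$ & $g$\\
$T^2$ & $-\one$ & $-\one$ & $-\one$ & $-\one$ & $\one$\\ \hline
free invariant & $\ZM$ & $\ZM$ & $\ZM_2$ & $\ZM$ & $\ZM_2$\\
predicted to survive & $\ZM_{16}$ & $\ZM_8$ & $\ZM_2$ & $\ZM_4$ & $\ZM_2$\\ \hline
\end{tabular}
\end{equation}
Class AII contains the topological insulator and class DIII the B phase of
helium-3. Interactions can destroy a free invariant \cite{FK}. The last row of
the table rests on effective field theory and on arguments about surface states
\cite{QHZ,FCV,WS,Wi,FH}. Proofs for lattice systems exist in lower dimensions.
Fermionic chains are treated in \cite{BS,BO}. In dimension two there are the Hall
conductance \cite{KS1}, the indices of Ogata \cite{Og} and Sopenko \cite{So}, and
the many-body Fu--Kane--Mele index of Bachmann, Bols and Rahnama \cite{BBR}, which
is the closest earlier result. We know of no such proof in dimension three. Here
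the prediction is established for the two $\ZM_2$-classes, and modulo $2$ for the
other three. Nothing is proved about even values of the integer invariants.

Several ingredients have a history in physics. Joining two insulators by a path
that breaks time reversal, and counting the layers pumped to the surface, goes
back to \cite{QHZ,TK}. Rigorous frameworks for such pumps are given in
\cite{KS2,Ku}. That fermion parity under twisted boundary conditions detects a
superconductor is due to \cite{RG,Ki1}, and the Chern number over two twist angles
to \cite{NTW}. What is added here is a local version of these invariants, which
needs neither a torus nor a Hamiltonian, together with its composition law and
its evaluation.

\section{Fermion parity and $\ZM_2$-valued spectral flow}
\label{sec-flow}

Let us start with one fermionic mode, that is, two Majorana operators $c_1,c_2$.
The Hamiltonians $(2t-1)\,\imath c_1c_2$ and $|2t-1|\,\imath c_1c_2$ have the same
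spectrum for every $t\in[0,1]$. Along the first path the parity of the ground
state changes, and along the second it does not. The corresponding paths of
skew-symmetric matrices are the two basic examples of \cite{CPS}, and the
$\ZM_2$-valued spectral flow tells them apart.

In general, let $\Hh$ be a separable real Hilbert space. It is shown in
\cite[Sections 2 and 4]{CPS} that each norm continuous path of skew-adjoint
Fredholm operators with invertible end points has a flow $\SF_2\in\ZM_2$. The flow
is additive under concatenation and direct sums, invariant under homotopies with
fixed end points, and zero on paths of invertibles. In finite dimension, a path
from $A$ to $B^*AB$ has flow $1$ exactly if $\det(B)<0$.

Given a complex structure $J$ on $\Hh$, let $\Oo_J$ be the group of orthogonal
operators commuting with $J$ modulo compacts. For $O\in\Oo_J$ set
$$
j(O)\;=\;\tfrac12\dim\Ker(J+OJO^*)\ \mathrm{mod}\ 2\;.
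$$
We use the following three facts.
\begin{enumerate}[(S1)]
\item The map $j:\Oo_J\to\ZM_2$ is a norm continuous homomorphism
\cite{CO}, \cite[Section~5]{CPS}.
\item $j(O)$ is the flow along the segment from $J$ to $OJO^*$
\cite[Section~6]{CPS}.
\item Let $\omega_J$ be the pure quasi-free state given by $J$. If
$\omega_{OJO^*}$ is a vector state in the Fock representation of $\omega_J$, the
vector has parity $(-1)^{j(O)}$ \cite{AE,CO}.
\end{enumerate}

The next lemma computes the parity created by cutting a periodic operator. It is
a version of Kitaev's formula \cite{Ki1} with infinite dimensional fibers.

\begin{lemma}
\label{lem-cut}
Let $O(k)=\sum_mO_me^{-\imath mk}$ be a norm smooth loop of unitaries on the
complexification of $\Hh$, each commuting with $J$ modulo compacts. Let
$\OO=(O_{m-n})_{m,n\in\ZM}$, and let $S$ be multiplication by $s_m$, where
$s_m=-1$ for $m>0$ and $s_m=1$ otherwise. Then $Y=\OO^{-1}S\OO S$ commutes with
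$J$ modulo compacts. If $\overline{O(k)}=O(-k)$, then
$$
j(Y)\;=\;j(O(0))+j(O(\pi))\;.
$$
\end{lemma}

{\bf Proof.} The entries $(s_ms_n-1)O_{m-n}$ of $D=S\OO S-\OO$ decay rapidly in
$|m|+|n|$. Hence $Y-\one=\OO^{-1}D$ is a norm limit of finite block matrices whose
entries commute with $J$ modulo compacts. This is the first claim.

For even $L$ and $-L/2<m,n\le L/2$, define orthogonal operators by
$(\OO_L^\pm)_{mn}=\sum_{r\in\ZM}(\pm1)^rO_{m-n+rL}$. The entries of
$D_L=S\OO^-_LS-\OO_L^+$ are
$$
\sum_{r\in\ZM}\big((-1)^rs_ms_n-1\big)\,O_{m-n+rL}\;.
$$
Every non-zero term with $r\neq0$ has $|m-n+rL|>L/2$, so $D_L\to D$ in norm.
Moreover $(\OO^+_L)^{-1}\to\OO^{-1}$ uniformly on unit vectors supported in a fixed
finite set of sites. Thus $(\OO_L^+)^{-1}S\OO_L^-S=\one+(\OO_L^+)^{-1}D_L$, extended
by the identity, converges to $Y$ in norm. By (S1) and $j(S)=0$,
$$
j(Y)\;=\;j(\OO_L^+)+j(\OO_L^-)\qquad\text{for large }L\;.
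$$
The Fourier transform decomposes $\OO_L^\pm$ into the $O(k)$ with
$e^{\imath kL}=\pm1$. A pair $k\neq-k$ gives a real block on $\Hh\oplus\Hh$. This block
depends continuously on $k$ and equals $O(0)\oplus O(0)$ at $k=0$, so it does not
contribute. Only $k=0$ and $k=\pi$ remain, and each occurs once. \hfill$\Box$

\section{Preliminaries on lattice fermions}
\label{sec-prelim}

Fix a column of \eqref{eq-table}. Let $G$ be the group of unit elements of $\KM$,
so that $G$ is $\{\pm1\}$, $\mathrm U(1)$ or $\mathrm{SU}(2)$, and set
$G_0=G\cap\CM$. Let $E$ be a left $\KM$-module of finite even real dimension, with
a $G$-invariant real scalar product and an orthogonal map $T$ satisfying the
relations in the table. The algebra of observables $\Aa$ is the C$^*$-algebra
generated by self-adjoint elements $c(\xi)$, real linear in
$\xi\in\ell^2(\ZM^3,E)$, with $c(\xi)^2=\|\xi\|^2$. The subalgebra belonging to
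$Z\subset\ZM^3$ is $\Aa_Z$.

Letting $g\in G$ act on the sites of a set $X$ defines an automorphism $\rho_g^X$,
and we write $\rho_g$ if $X$ is the whole lattice. Even means invariant under
$\rho_{-1}$. Time reversal is the antilinear automorphism with
$\tau(c(\xi))=c(T\xi)$. It acts on states by
$\bar\omega(a)=\overline{\omega(\tau^{-1}a)}$. Stacking two systems means passing
to $E\oplus E'$ and is denoted by $\otimes$. A state is \emph{atomic} if it is a
$G$-invariant product of pure states of the single sites. These need not be
quasi-free or equal to each other.

Distances $d$ are taken in the maximum norm. The letter $f$ stands for a
non-increasing function that decays faster than every power, and may change from
line to line. An \emph{interaction} is a family of even self-adjoint elements
$\Phi(Y,t)\in\Aa_Y$, indexed by finite sets $Y$ and piecewise continuous in $t$ on a
compact interval, such that
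\begin{equation}
\label{eq-decay}
\sup_{x,t}\ \sum_{Y\ni x}(1+\diam Y)^p\,\|\Phi(Y,t)\|\;<\;\infty
\qquad\text{for all }p\;.
\end{equation}
It generates an automorphism $\alpha$, the infinite volume limit of
$a\mapsto UaU^*$, where $U$ is the final value of the solution of
$\imath\dot U_t=\sum_Y\Phi(Y,t)U_t$ starting at $\one$. The Lieb--Robinson bound
\cite{NSY} states that, for even $a\in\Aa_Z$ and $b\in\Aa_Y$,
\begin{equation}
\label{eq-LR}
\|[\alpha(a),b]\|\;\le\;\|a\|\,\|b\|\sum_{z\in Z,\,y\in Y}f(d(z,y))\;.
\end{equation}
It also holds between intermediate times, and $f$ depends only on the bounds
\eqref{eq-decay} and the length of the time interval.

An \emph{evolution} is such an automorphism together with its interaction. It acts
on states by $\alpha\omega=\omega\circ\alpha^{-1}$. Products and inverses are formed
by concatenating and reversing interactions, and
$\bar\alpha=\tau\alpha\tau^{-1}$ has the interaction $-\tau(\Phi)$. The $\rho_g^X$
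are evolutions with single-site interactions. An evolution is \emph{invariant} if
each $\Phi(Y,t)$ is $G$-invariant, and \emph{symmetric} if moreover
$\tau(\Phi)=-\Phi$. Symmetric evolutions give the usual notion of phase, because
quasi-adiabatic transport along a smooth, uniformly gapped path of symmetric
Hamiltonians is of this form \cite{BMNS,NSY}.

Let $\Lambda_+=\{x_3>0\}$ and $\Lambda_-=\{x_3\le0\}$. Keeping only the terms with
$Y\subset\Lambda_\pm$ gives an evolution $\alpha_\pm$. This truncation commutes
exactly with products, inverses and time reversal.

Two evolutions \emph{agree away from} $X$, written $\alpha\sim_X\alpha'$, if there is
an $f$ such that
$$
\|\alpha(a)-\alpha'(a)\|\;\le\;|Z|\,f(d(Z,X))\,\|a\|
$$
for all finite $Z$ and even $a\in\Aa_Z$. The same definition is used for states.

\begin{lemma}
\label{lem-loc}
{\rm (i)} If the interactions of $\alpha$ and $\alpha'$ coincide on all $Y$ with
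$d(Y,X)>\diam Y$, then $\alpha\sim_X\alpha'$.

{\rm (ii)} If $\alpha\sim_X\alpha'$, $\beta\sim_X\beta'$ and $\omega\sim_X\omega'$,
then $\alpha\beta\sim_X\alpha'\beta'$, $\alpha^{-1}\sim_X\alpha'^{-1}$ and
$\alpha\omega\sim_X\alpha'\omega'$.

The estimates are uniform over families for which the hypotheses,
\eqref{eq-decay} and the time intervals are uniform.
\end{lemma}

{\bf Proof.} (i) If the two terms differ on a set $Y\ni y$, then
$d(y,X)\le2\diam Y$. So the differences of the terms containing $y$ have total norm
at most $f(d(y,X))$. Duhamel's formula and \eqref{eq-LR} bound
$\|\alpha(a)-\alpha'(a)\|$ by $\|a\|\sum_{z\in Z}\sum_yf(d(z,y))f(d(y,X))$, which has
the required form.

(ii) Let $Z^r$ be the $r$-neighborhood of $Z$. Apply (i) to $\beta$ and its
truncation to $Z^r$. This gives an even $a_r\in\Aa_{Z^r}$ with $\|a_r\|=\|a\|$ and
$\|\beta(a)-a_r\|\le|Z|f(r)\|a\|$. Take $r=d(Z,X)/2$ and use
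$|Z^r|\le(2r+1)^3|Z|$. Then $\alpha\beta\sim_X\alpha'\beta$, and in the same way
$\omega\circ\beta\sim_X\omega'\circ\beta$, for every evolution $\beta$. Composition
from the left with an automorphism or a state does not increase norms. All claims
follow, using $\alpha^{-1}-\alpha'^{-1}=\alpha^{-1}(\alpha'-\alpha)\alpha'^{-1}$ for
the inverse. \hfill$\Box$

Let $\omega_0$ be atomic, with GNS space $\Ff$ and cyclic vector $\Omega$. The group
$G$ acts on $\Ff$ by unitaries $\Uu_g$ fixing $\Omega$, and $\Uu_{-1}$ is the parity.
Let $\pi_x\in\Aa_{\{x\}}$ be the support projection of $\omega_0$ at the site $x$.

\begin{lemma}
\label{lem-normal}
Fix $f$. Every even pure state $\eta$ with $\eta(\one-\pi_x)\le f(|x|)$ for all $x$
is the vector state of a unique line $\ell(\eta)\subset\Ff$, and this line has a
definite parity. On the set of these states, $\eta\mapsto\ell(\eta)$ is continuous
from the weak-$*$ topology to the norm topology.
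\end{lemma}

{\bf Proof.} The $\pi_x$ are even, so they commute. In the GNS representation of
$\eta$, with cyclic vector $\xi$, the projection $P_R=\prod_{|x|>R}\pi_x$ satisfies
\begin{equation}
\label{eq-tight}
\|(\one-P_R)\xi\|^2\;\le\;\sum_{|x|>R}f(|x|)\;\longrightarrow\;0\;.
\end{equation}
Hence $P_R\neq0$ for large $R$. The full matrix algebra of the sites $|x|\le R$ acts
on the range of $P_R$, so this range contains a unit vector fixed by all $\pi_x$.
Its state is $\omega_0$. The representation is irreducible, so it is equivalent to
the one on $\Ff$. The line is unique by irreducibility, and invariant under
$\Uu_{-1}$ because $\eta$ is even.

On $\Ff$ each $P_R$ has finite rank. The lines satisfying \eqref{eq-tight} for all
$R$ therefore form a compact set. The map from lines to states is continuous and
injective, so it is a homeomorphism from this set onto its image. \hfill$\Box$

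\section{An invariant of states concentrated at a plane}
\label{sec-plane}

In this section the lattice is $\ZM^3$, $\Lambda_+$ or $\Lambda_-$, and
$\Pi_i=\{x_i=0\}$. A pair $(\alpha,\omega_0)$ of an invariant evolution and an
atomic state is \emph{admissible} if $\alpha\omega_0\sim_{\Pi_3}\omega_1$ for some
atomic state $\omega_1$, called a target. For $g,h\in G_0$ define
\begin{equation}
\label{eq-eta}
\rho_1=\rho_g^{\{x_1>0\}},\quad
\rho_2=\rho_h^{\{x_2>0\}},\quad
\sigma=\alpha^{-1}\rho_1\alpha,\quad
\eta_{g,h}=\sigma^{-1}\rho_2\,\sigma\,\omega_0\;.
\end{equation}
The automorphisms $\rho_1$ and $\rho_2$ commute, and they fix every atomic state.

\begin{lemma}
\label{lem-eta}
For an admissible pair, $\eta_{g,h}(\one-\pi_x)\le f(|x|)$ uniformly in $g$ and $h$.
\end{lemma}

{\bf Proof.} We use Lemma~\ref{lem-loc} throughout. For $i=1,2$, conjugation by
$\rho_i$ changes only those terms of an invariant interaction that cross $\Pi_i$.
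So $\rho_i\alpha\sim_{\Pi_i}\alpha\rho_i$. For $i=1$ this gives
$\sigma\sim_{\Pi_1}\rho_1$, hence $\eta_{g,h}\sim_{\Pi_1}\omega_0$. For $i=2$ it gives
$\rho_2\sigma\sim_{\Pi_2}\sigma\rho_2$, hence $\eta_{g,h}\sim_{\Pi_2}\omega_0$. Finally,
$$
\sigma\omega_0\;\sim_{\Pi_3}\;\alpha^{-1}\rho_1\omega_1\;=\;\alpha^{-1}\omega_1
\;\sim_{\Pi_3}\;\omega_0\;.
$$
Thus $\rho_2\sigma\omega_0\sim_{\Pi_3}\sigma\omega_0$ and
$\eta_{g,h}\sim_{\Pi_3}\omega_0$. Evaluating the three relations on $\one-\pi_x$
gives the bound $f(|x_i|)$ for each $i=1,2,3$. \hfill$\Box$

The states $\eta_{g,h}$ are even, pure and weak-$*$ continuous in $(g,h)$. By
Lemma~\ref{lem-normal} they define a continuous family of lines $\ell_{g,h}$ in
$\Ff$. If $g=1$ or $h=1$, then $\ell_{g,h}=\CM\Omega$. For $\KM=\CM$ and $\KM=\HM$
the family is a line bundle $\ell$ over the torus $G_0\times G_0$, and we write
$c_1(\ell)\in\ZM$ for its Chern number. The following fact is well known
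\cite{HPB}.

\begin{lemma}
\label{lem-inv}
Suppose that $(g,h)\mapsto(\overline g,\overline h)$ lifts to a linear involution of
a line bundle $\ell$ over the torus. Then $(-1)^{c_1(\ell)}$ is the product of the
signs by which the involution acts on the fibers over the four points
$(\pm1,\pm1)$.
\end{lemma}

{\bf Proof.} One may assume that bundle and involution are smooth, and choose an
invariant Hermitian connection. The cylinder $\{\operatorname{Im}h\ge0\}$ carries
half of the total curvature. By Stokes' theorem, $(-1)^{c_1(\ell)}$ is the quotient
of the holonomies along the circles $h=1$ and $h=-1$. The involution exchanges the
two arcs joining the fixed points on such a circle. So the holonomy is the product
of the signs at these two points. \hfill$\Box$

\begin{lemma}
\label{lem-even}
For $\KM=\HM$, the number $c_1(\ell)$ is even.
\end{lemma}

{\bf Proof.} Conjugation by the quaternion $\mathbf j$ inverts $G_0$, while
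$\rho_{\mathbf j}$ commutes with $\alpha$ and fixes $\omega_0$. So $\Uu_{\mathbf j}$
maps $\ell_{g,h}$ onto $\ell_{\overline g,\overline h}$. Its square is the parity,
which is constant on the torus and hence equal to $1$ on $\ell$. For
$g,h\in\{\pm1\}$ the state $\eta_{g,h}$ is $G$-invariant. Then $\ell_{g,h}$ carries a
character of $\mathrm{SU}(2)$, and this character is trivial. Now apply
Lemma~\ref{lem-inv}. \hfill$\Box$

\begin{definition}
For an admissible pair, $I(\alpha,\omega_0)\in\ZM_2$ is defined as follows. If
$\KM=\RM$, then $(-1)^{I(\alpha,\omega_0)}$ is the parity of $\ell_{-1,-1}$. If
$\KM=\CM$ or $\KM=\HM$, then $I(\alpha,\omega_0)$ is the class modulo $2$ of
$c_1(\ell)$ or $\frac12c_1(\ell)$ respectively.
\end{definition}

Note that $I$ depends only on $\omega_0$ and the automorphism $\alpha$, and not on
the interaction that generates it.

\begin{prop}
\label{prop-I}
Let $(\alpha,\omega_0)$ be admissible with target $\omega_1$.
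\begin{enumerate}[{\rm (i)}]
\item If $\alpha\omega_0$ is atomic, then $I(\alpha,\omega_0)=0$.
\item $I$ is additive under stacking, and
$I(\bar\alpha,\bar\omega_0)=I(\alpha,\omega_0)$.
\item Let $\alpha^s$, $s\in[0,1]$, be invariant evolutions such that
$s\mapsto\alpha^s(a)$ is continuous for all $a\in\Aa$. If the time intervals, the
bounds \eqref{eq-decay} and the relation $\alpha^s\omega_0\sim_{\Pi_3}\omega_1$ are
uniform in $s$, then $I(\alpha^s,\omega_0)$ is constant.
\item If $(\beta,\omega_1)$ is admissible, then so is $(\beta\alpha,\omega_0)$, and
$$
I(\beta\alpha,\omega_0)\;=\;I(\beta,\omega_1)+I(\alpha,\omega_0)\;.
$$
In particular, $I(\alpha^{-1},\omega_1)=I(\alpha,\omega_0)$.
\end{enumerate}
\end{prop}

{\bf Proof.} (i) Here $\sigma\omega_0=\omega_0$, so $\eta_{g,h}=\omega_0$.

(ii) Under stacking the lines are tensored, so parities multiply and Chern numbers
add. Time reversal is implemented by an antiunitary map between the GNS spaces of
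$\omega_0$ and $\bar\omega_0$. This map preserves parity. It sends $\ell_{g,h}$ to the
line of $(\bar\alpha,\bar\omega_0)$ over $(TgT^{-1},ThT^{-1})$, so $c_1$ changes at
most by a sign.

(iii) The bound of Lemma~\ref{lem-eta} is uniform in $s$. By
Lemma~\ref{lem-normal} the lines are jointly continuous in $(s,g,h)$.

(iv) Admissibility follows from Lemma~\ref{lem-loc}. For the formula we adapt the
rotation trick of $K$-theory. Stack two copies of the system. The exchange of the
copies at the site $x$ is implemented by the parity operator $F_x$ of the modes
$(\xi,-\xi)\in E\oplus E$ at that site. This is an even, $G$-invariant, self-adjoint
unitary. Let $R_\theta$ be the invariant evolution given by
$e^{\imath\theta F_x/2}$ at every site. Then $R_0$ is the identity and $R_\pi$
exchanges the copies. The vector describing $\omega_1\otimes\omega_1$ at $x$ is an
eigenvector of $F_x$, so every $R_\theta$ fixes $\omega_1\otimes\omega_1$. Set
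$$
\Gamma_\theta\;=\;(\beta\otimes\mathrm{id})\,R_\theta\,(\alpha\otimes\mathrm{id})\;,
\qquad\theta\in[0,\pi]\;.
$$
If $\omega_2$ is a target of $(\beta,\omega_1)$, then
$\Gamma_\theta(\omega_0\otimes\omega_1)\sim_{\Pi_3}\omega_2\otimes\omega_1$ uniformly
in $\theta$. By (iii), $I(\Gamma_\theta,\omega_0\otimes\omega_1)$ is constant. At
$\theta=0$ it equals $I(\beta\alpha,\omega_0)$, by (i) and (ii). At $\theta=\pi$ one
has $\Gamma_\pi=R_\pi(\alpha\otimes\beta)$. The factor $R_\pi$ commutes with $\rho_1$
and so drops out of \eqref{eq-eta}. The value is therefore
$I(\alpha,\omega_0)+I(\beta,\omega_1)$. The last claim is the case
$\beta=\alpha^{-1}$. \hfill$\Box$

\section{Definition and basic properties of the index}
\label{sec-def}

\begin{definition}
\label{def-SRE}
A state $\omega$ on $\Aa$ is \emph{symmetric and short-range entangled} if
$\bar\omega=\omega$ and if, possibly after stacking with a time reversal invariant
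atomic state,
\begin{equation}
\label{eq-SRE}
\omega\;=\;\beta\,\omega_0
\end{equation}
with $\omega_0$ atomic and $\beta$ an invariant evolution. Two such states are in
the \emph{same phase} if, after stacking each with a time reversal invariant atomic
state, a symmetric evolution maps one to the other.
\end{definition}

Neither $\beta$ nor $\omega_0$ has to respect time reversal. We call $\omega$
\emph{layered} if, for some $i\in\{1,2,3\}$, one can choose $\beta$ such that each
term of its interaction is supported in a plane $\{x_i=\text{const}\}$.

Time reversal turns \eqref{eq-SRE} into $\omega=\bar\beta\bar\omega_0$. So the
invariant evolution
$$
\gamma\;=\;\bar\beta^{-1}\beta
$$
maps the atomic state $\omega_0$ to the atomic state $\bar\omega_0$. By
Lemma~\ref{lem-loc}, $\gamma_+\sim_{\Lambda_-}\gamma$. Hence $(\gamma_+,\omega_0)$ is
an admissible pair on the lattice $\Lambda_+$, with target $\bar\omega_0$. Here and
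below, atomic states are tacitly restricted to the half-space.

\begin{definition}
The index of a symmetric short-range entangled state is
$$
\Ind(\omega)\;=\;I(\gamma_+,\omega_0)\;\in\;\ZM_2\;.
$$
\end{definition}

\begin{theorem}
\label{theo-main}
In each of the five classes, $\Ind(\omega)$ is independent of the choices made in
Definition~\ref{def-SRE}. For symmetric short-range entangled states $\omega$ and
$\omega'$ the following hold.
\begin{enumerate}[{\rm (i)}]
\item If $\omega$ and $\omega'$ are in the same phase, then
$\Ind(\omega)=\Ind(\omega')$.
\item $\Ind(\omega\otimes\omega')=\Ind(\omega)+\Ind(\omega')$, and the index vanishes
on atomic and on layered states.
\item If $\omega\sim_{\Lambda_-}\omega'$ or $\omega\sim_{\Lambda_+}\omega'$, then
$\Ind(\omega)=\Ind(\omega')$.
\end{enumerate}
\end{theorem}

{\bf Proof.} Stacking with a time reversal invariant atomic state, on which $\beta$
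acts trivially, does not change $I(\gamma_+,\omega_0)$. When two choices or two
states are compared, we may therefore add the auxiliary systems of both.

Let $\omega=\beta\omega_0$ and $\omega'=\beta'\omega_0'$ with
$\omega\sim_{\Lambda_-}\omega'$. Then $\delta=\beta^{-1}\beta'$ satisfies
$\delta\omega_0'\sim_{\Lambda_-}\omega_0$. So $(\delta_+,\omega_0')$ is admissible on
$\Lambda_+$ with target $\omega_0$. Truncation commutes with products, inverses and
time reversal, which gives $\gamma'_+=\bar\delta_+^{-1}\gamma_+\delta_+$ as
automorphisms. By Proposition~\ref{prop-I}(iv) and (ii),
$$
I(\gamma_+',\omega_0')
\;=\;I(\bar\delta_+,\bar\omega_0')+I(\gamma_+,\omega_0)+I(\delta_+,\omega_0')
\;=\;I(\gamma_+,\omega_0)\;.
$$
For $\omega'=\omega$ this shows that the index is well defined. In general it is
the first case of (iii).

The same argument applies to $I(\gamma_-,\omega_0)$ when
$\omega\sim_{\Lambda_+}\omega'$. For the second case it thus suffices to prove
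$I(\gamma_-,\omega_0)=I(\gamma_+,\omega_0)$. Let $\gamma^s$ be obtained from $\gamma$
by multiplying all terms that meet both half-spaces by $s\in[0,1]$. Then
$\gamma^s\omega_0\sim_{\Pi_3}\bar\omega_0$ uniformly in $s$, and $\gamma^s(a)$ is
continuous in $s$ by Duhamel's formula. Proposition~\ref{prop-I}, now on the
lattice $\ZM^3$, yields
$$
I(\gamma_+,\omega_0)+I(\gamma_-,\omega_0)\;=\;I(\gamma^0,\omega_0)
\;=\;I(\gamma,\omega_0)\;=\;0\;.
$$
The first equality holds because $\gamma^0$ acts separately on the two half-spaces,
so that the lines are tensor products.

For (i), let $\omega'=\alpha\omega$ with $\alpha$ symmetric, and take
$\beta'=\alpha\beta$. Since $\bar\alpha_+=\alpha_+$, one gets $\gamma'_+=\gamma_+$.

Additivity in (ii) follows from Proposition~\ref{prop-I}(ii). Atomic states are
layered, so let $\omega$ be layered in the direction $i$. If $i=3$, then
$\gamma_+\omega_0$ is atomic. If $i=1$, then $\sigma=\rho_1$ in \eqref{eq-eta}. If
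$i=2$, then $\sigma$ commutes with $\rho_2$. In each case $\eta_{g,h}=\omega_0$.
\hfill$\Box$

\section{An index formula for free superconductors}
\label{sec-formula}

A gapped quadratic Hamiltonian $\frac\imath4\sum A_{ab}c_ac_b$ is given by an
invertible skew-adjoint operator $A$ on $\ell^2(\ZM^3,E)$. We label quasi-free
states so that its ground state is $\omega_J$ with $J=A|A|^{-1}$. Time reversal
maps $J$ to $-TJT^{-1}$.

Suppose that $A_t$ is a piecewise smooth path of such operators, translation
invariant and with smooth symbols. Let $J_t=A_t|A_t|^{-1}$ and
$K_t=\frac12J_t\dot J_t$, so that $\dot J_t=[K_t,J_t]$. The solution of
$\dot O_t=K_tO_t$ with $O_0=\one$ then satisfies $O_tJ_0O_t^*=J_t$. The kernel of
$K_t$ decays rapidly, so $K_t$ defines a quadratic interaction. Its evolution,
which we call the \emph{transport} along the path, sends $c(\xi)$ to $c(O_t\xi)$
and $\omega_{J_0}$ to $\omega_{J_t}$. Truncating the evolution means compressing
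$K_t$ to the half-space.

Let now $\KM=\RM$. Let $A$ be translation invariant and invertible, with smooth
symbol, and suppose $TAT^{-1}=-A$. For $k=(k_1,k_2)$, let $\widehat A(k)$ be the
fiber of the compression of $A$ to $\Lambda_+$. It is a Toeplitz operator on the
half-line, and it is real for $k\in\{0,\pi\}^2$. Its kernel is then invariant under
the complex structure $T$ and consists of Kramers pairs of Majorana surface modes.

\begin{theorem}
\label{theo-formula}
The ground state $\omega$ of $A$ is symmetric and short-range entangled, and
$$
\Ind(\omega)\;=\;\sum_{k\in\{0,\pi\}^2}\tfrac12\dim_\RM\Ker\big(\widehat A(k)\big)
\ \ \mathrm{mod}\ 2\;.
$$
\end{theorem}

{\bf Proof.} As $T$ is skew-adjoint and anticommutes with $A$, the operators
\begin{equation}
\label{eq-path}
A_\theta\;=\;\cos\theta\,A+\sin\theta\,T\;,\qquad
A_\theta^2\;=\;\cos^2\theta\,A^2-\sin^2\theta\;,
\end{equation}
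are invertible. Let $\beta$ be the transport from $\theta=\frac\pi2$ to $\theta=0$.
It maps the atomic state $\omega_0=\omega_T$ to $\omega$, which proves the first
claim.

Since $-TA_\theta T^{-1}=A_{-\theta}$, the evolution $\gamma$ is the transport from
$\theta=\frac\pi2$ to $\theta=-\frac\pi2$. We close this path by returning from $-T$
to $T$ along \eqref{eq-path}, with $A$ replaced by the constant value of its symbol
at momentum zero. The added transport acts on single sites and commutes with
$\rho_1$, so it does not change \eqref{eq-eta}. Let $A_t$, $t\in[0,1]$, be the
resulting loop. It is based at $J=T$. Let $\widehat O_t$ be its truncated transport
and put $O=\widehat O_1$.

The fibers $\widehat O_t(k)$ are norm smooth in $k$. Modulo compacts they are the
Toeplitz operators of the untruncated transport, because both solve the same
differential equation in the Calkin algebra. In particular $O(k)$ commutes with $J$
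modulo compacts.

Let $S_i$ be multiplication by $-1$ on $\{x_i>0\}$, and set
$$
\Sigma\;=\;O^{-1}S_1O\;,\qquad V\;=\;\Sigma^{-1}S_2\Sigma S_2\;.
$$
Then $\eta_{-1,-1}=\omega_{VJV^*}$. By Lemma~\ref{lem-cut} in the variable $k_1$, each
fiber $\Sigma(k_2)S_1$ commutes with $J$ modulo compacts, and hence so does
$\Sigma(k_2)$. We can thus apply the lemma in the variable $k_2$, and afterwards in
$k_1$. With (S3) and $j(S_1)=0$ this gives
$$
\Ind(\omega)\;=\;j(V)\;=\;\sum_{k_2\in\{0,\pi\}}j\big(\Sigma(k_2)S_1\big)
\;=\;\sum_{k\in\{0,\pi\}^2}j\big(O(k)\big)\;.
$$

Fix $k\in\{0,\pi\}^2$. For $s,t\in[0,1]$, the skew-adjoint operator
$$
(1-s)\,\widehat A_t(k)+s\,\widehat O_t(k)J\widehat O_t(k)^*
$$
is Fredholm, because its symbol $(1-s)A_t+sJ_t$ is invertible. It is invertible on
the sides $t=0$ and $s=1$ of the square. On the side $t=1$ it is the segment from
$J$ to $O(k)JO(k)^*$. Homotopy invariance and (S2) therefore show
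$$
j\big(O(k)\big)\;=\;\SF_2\big(t\in[0,1]\mapsto\widehat A_t(k)\big)\;.
$$
The part of the loop that acts on single sites is invertible and does not
contribute. On the remaining part, \eqref{eq-path} holds with $\widehat A(k)$ in
place of $A$. The space $N=\Ker(\widehat A(k))$ reduces this path, which is
invertible on $N^\perp$. On $N$ the path is $\sin\theta\,T$. This is a direct sum of
$\frac12\dim N$ crossings of the first kind described in Section~\ref{sec-flow}, and
each of them has flow $1$. \hfill$\Box$

\section{States of non-trivial index in the five classes}
\label{sec-ex}

With $X=\binom{0\ 1}{1\ 0}$, $Z=\binom{1\ \ \,0}{0\ -1}$ and
$\varepsilon=\binom{0\ -1}{1\ \ \,0}$, consider the real $4\times4$ matrices
$$
s_1=X\otimes X,\quad s_2=X\otimes Z,\quad s_3=Z\otimes\one,\quad
e_0=\varepsilon\otimes\one,\quad e_1=X\otimes\varepsilon\;.
$$
They anticommute pairwise. The $s_i$ are symmetric with square $\one$, and $e_0,e_1$
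are skew-symmetric with square $-\one$. The lattice Dirac operator with symbol
\begin{equation}
\label{eq-Dirac}
A(k)\;=\;\imath\sum_{i=1}^3\sin k_i\;s_i+\Big(2-\sum_{i=1}^3\cos k_i\Big)e_0
\end{equation}
is real, skew-adjoint and invertible, and it anticommutes with $e_1$.

Take $E=\RM^4\otimes\KM$, the Hamiltonian $A\otimes\one$, and $T=e_1\otimes t$. Here
$t$ is complex conjugation in class AII, right multiplication by $\mathbf j$ in
class CII, and the identity in the other classes. The relations \eqref{eq-table}
then hold. Let $\omega_\KM$ be the ground state. These are the standard generators
of the five strong phases \cite{SRFL,Ki2}. In class AII one obtains the lattice
model of the strong topological insulator \cite{QHZ}, and in class DIII a lattice
version of the B phase of helium-3.

\begin{theorem}
\label{theo-Dirac}
In each of the five classes, $\omega_\KM$ is symmetric and short-range entangled,
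and $\Ind(\omega_\KM)=1$.
\end{theorem}

{\bf Proof.} Let first $\KM=\RM$, fix $(k_1,k_2)\in\{0,\pi\}^2$, and put
$M=2-\cos k_1-\cos k_2$. The matrix $e_0^{-1}s_3$ is a symmetric involution that
anticommutes with $e_0$, so both of its eigenspaces have dimension $2$. On them,
$e_0^{-1}A$ has the symbols $M-e^{\mp\imath k_3}$. Thus $e_0^{-1}\widehat A(k_1,k_2)$
consists of two copies of $M$ minus the unilateral shift and two copies of its
adjoint. The kernel has dimension $2$ for $M=0$ and is trivial for $M=2$ and $M=4$.
As $M=0$ occurs at exactly one of the four momenta, Theorem~\ref{theo-formula} gives
$\Ind(\omega_\RM)=1$.

In the other classes take the transport along
$(\cos\theta\,A+\sin\theta\,e_1)\otimes\one$, starting at $\omega_{e_1\otimes\one}$.
State and evolution are $G$-invariant, so $\omega_\KM$ is short-range entangled. The
factor $t$ commutes with the transport. Hence $(\gamma_+,\omega_0)$ consists of
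$\dim_\RM\KM$ stacked copies of the pair for $\KM=\RM$.

Let $\KM=\CM$. Complex conjugation on $E$ induces an automorphism that commutes
with $\gamma_+$, fixes $\omega_0$ and inverts $G$. It is implemented on $\Ff$ by the
parity of the second copy, which therefore gives an involution of $\ell$ as in
Lemma~\ref{lem-inv}. Over $(-1,-1)$ the line is the tensor product of two copies of
the odd line found for $\KM=\RM$, so the sign there is $-1$. Over the other three
points the line is $\CM\Omega$ and the sign is $1$. Hence $c_1(\ell)$ is odd.

Let $\KM=\HM$. As a system with symmetry $G_0$, this consists of two copies of the
previous case, because $\HM=\CM\oplus\CM\mathbf j$. So $c_1(\ell)$ is twice an odd
number. \hfill$\Box$

\begin{corollary}
\label{cor-main}
In any of the five classes, let $\omega$ be in the phase of an odd number of copies
of $\omega_\KM$, possibly stacked with finitely many layered states.
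\begin{enumerate}[{\rm (i)}]
\item The state $\omega$ is not in the phase of an atomic state, nor in the phase
of a stack of layered states.
\item No symmetric short-range entangled state agrees with $\omega$ away from
$\Lambda_-$ and with a time reversal invariant atomic state away from $\Lambda_+$.
\end{enumerate}
\end{corollary}

{\bf Proof.} Theorems~\ref{theo-main} and \ref{theo-Dirac} give $\Ind(\omega)=1$,
while the other states in (i) have index $0$. By Theorem~\ref{theo-main}(iii), a
state as in (ii) would have both index $1$ and index $0$. \hfill$\Box$

The interactions excluded by (i) may have any strength, need not be translation
invariant, and may involve auxiliary degrees of freedom. Statement (ii) is the
interacting counterpart of the protection of the surface cone. It does not exclude
gapped symmetric surfaces with topological order. Such surfaces are expected to
exist \cite{FCV,WS}, but they are not short-range entangled.

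\end{document}
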